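\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\et}{\overline{\eth}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title[$L^2$-$\db$ complexes and analytic Todd classes]{On the $L^2$-$\db$ complexes and the analytic Todd classes of varieties with arbitrary singularities}
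\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an irreducible complex projective variety endowed with the Fubini-Study metric. With no assumption on $\sing(X)$ we prove that, for every $p$, the rolled-up operators of both the maximal and the minimal $L^2$-$\db$ complex of $(p,\bullet)$-forms have compact resolvent. The forms may take values in any Hermitian holomorphic vector bundle over a resolution of $X$, and no positivity is required. It follows that all the $L^2$-$\db$-cohomology groups of $X$ are finite dimensional, that they satisfy the Hodge theorem and Serre duality, and that each of these complexes defines a class in $K_0(X)$. In particular the absolute analytic Todd class, which Bei and Piazza constructed for isolated singularities, exists on every projective variety.
\end{abstract}

\maketitle

\noindent\textbf{Keywords}: Projective varieties, $L^2$-$\db$-cohomology, discrete spectrum, analytic K-homology.

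\medskip
\noindent\textbf{Mathematics subject classification (2020)}: 32W05, 32C18, 58J10, 19K33.

\tableofcontents

\section{Introduction}

Let $M$ be a compact Hermitian manifold and let $E\to M$ be a Hermitian holomorphic vector bundle. On $E$-valued $(p,\bullet)$-forms the operator $\db+\db^t$ has a unique self-adjoint extension $\et_{M,E,p}$, and this extension has compact resolvent. Three basic facts follow from this one analytic property:
\begin{itemize}
\item Dolbeault cohomology is finite dimensional and is represented by harmonic forms;
\item Serre duality holds;
\item there is a class $[\et_{M,E,p}]\in K_0(M):=KK_0(C(M),\C)$, whose pairings with holomorphic bundles are the Euler characteristics of the Riemann-Roch theorem.
\end{itemize}
For $p=0$ and $E$ trivial this class is the \emph{analytic Todd class} of $M$.

Consider now an irreducible projective variety $X\subset\C\mathbb{P}^N$ of dimension $n$, and let $h$ be the metric induced on $\reg(X)$ by a Hermitian metric of $\C\mathbb{P}^N$. If $X$ is singular then $h$ is incomplete, and $\db$ has a maximal and a minimal closed extension, which may differ already on curves. They give two self-adjoint operators
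$$\et_{E,p,\mathrm{abs}}:=\db_{\max}+\db^t_{\min},\qquad \et_{E,p,\mathrm{rel}}:=\db_{\min}+\db^t_{\max}$$
and two families of cohomology groups $H^{p,q}_{2,\db_{\max/\min}}(\reg(X),E)$. For isolated singularities there is a rich theory, see \cite{PS2}, \cite{FOV}, \cite{Rup}, \cite{OR}. For general singularities much less is available:
\begin{itemize}
\item Pardon and Stern \cite{PS1} computed $H^{n,q}_{2,\db_{\max}}$ and the dual groups $H^{0,q}_{2,\db_{\min}}$. Ruppenthal \cite{Rup} extended this to Hermitian spaces, and to line bundles on a resolution that are semipositive locally over $X$.
\item {\O}vrelid and Vassiliadou \cite{OV} proved that $H^{p,1}_{2,\db_{\max}}$ is finite dimensional.
\item The spectrum is discrete in some extreme degrees, such as functions \cite{LT}, \cite{Bei19} and $(n,0)$-forms \cite{Bei18}.
\end{itemize}
The results in the first item rest on the positivity that H\"ormander's estimates enjoy in bidegree $(n,q)$. In the other bidegrees the curvature of $h$, which is unbounded, enters with the wrong sign. To our knowledge even the finite dimensionality of $H^{0,2}_{2,\db_{\max}}$ for a general threefold is not in the literature.

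Bei and Piazza \cite{BP} set out to define analytic Todd classes of singular varieties by means of these operators. For $p=0$ and trivial coefficients they constructed $[\et_{\mathrm{abs}}]$ and $[\et_{\mathrm{rel}}]$ when $\dim(\sing(X))=0$, and $[\et_{\mathrm{rel}}]$ when $n=2$. The classes studied in \cite{Has}, \cite{Lott} and \cite{Bei23} are also confined to isolated singularities. As explained in \cite{Bei23}, the obstacle is the lack of a discreteness theorem.

\medskip
\noindent\emph{Our purpose is to remove this obstacle for all projective varieties, in all bidegrees and for both extensions.}

\begin{theorem}\label{main}
Let $X$ be an irreducible complex projective variety of dimension $n$, let $\pi:M\to X$ be a projective resolution and let $E\to M$ be any Hermitian holomorphic vector bundle, regarded as a bundle on $\reg(X)$. Then for $p=0,\dots,n$ the operators $\et_{E,p,\mathrm{abs}}$ and $\et_{E,p,\mathrm{rel}}$ on $L^2\Omega^{p,\bullet}(\reg(X),E,h)$ have compact resolvent.
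\end{theorem}

In the last section we deduce that the three facts listed at the beginning hold on $X$. In particular all the groups $H^{p,q}_{2,\db_{\max/\min}}(\reg(X),E)$ are finite dimensional, and the classes $[\et_{E,p,\mathrm{abs/rel}}]\in K_0(X)$ are always defined. We do not compute these groups algebraically. The proof uses that $X$ is algebraic, and we make no claim about general compact complex spaces.

Let us describe the argument, which involves no curvature estimate. A generic finite projection turns the problem into one on flat $\C^n$, with coefficients in a singular normed bundle. In Sections \ref{sec:tame} and \ref{sec:complexes} we enlarge the class of coefficients to \emph{tame complexes}, whose differentials may be unbounded and whose norms may involve iterated logarithms. We then argue by induction on $n$, integrating along a family of parallel lines. In Section \ref{sec:chains} the Dolbeault complex of each line is replaced by a complex of sequences of rational functions, indexed by the logarithm of the distance from the singular set. In Section \ref{sec:finite} this is replaced by a complex of finite rank, which turns out to be a tame complex on $\C^{n-1}$. For these replacements to be compatible with $\db$ in the base, the lines have to be made short. Section \ref{sec:proof} shows that, for a suitable direction, this change of metric is harmless on average.

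Several tools have classical origins. Compactness is expressed through the div-curl lemma for Hilbert complexes, as in \cite{Wau} and \cite{Pau}. Lemma \ref{onevar} is an elementary relative of the preparation theorem of Lion and Rolin \cite{LR}, and Lemma \ref{descent} is Galois descent of norms in residue characteristic zero. Our Cauchy kernels carry weight factors in the manner of \cite{BA}, and formula \eqref{muck} is of Muckenhoupt type \cite{Mu}.

\section{Background material}

We refer to \cite{BL} for Hilbert complexes. The operator $\db_{\max}$ is defined in the sense of distributions on $\reg(X)$, and $\db_{\min}$ is the closure of $\db$ on compactly supported smooth forms. The conjugate-linear Hodge star intertwines, up to signs, $\et_{E,p,\mathrm{abs}}$ and $\et_{E^*,n-p,\mathrm{rel}}$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$. Brackets are graded commutators. For $Z\subset\C^n$ we put $d_Z=\min(1,\dist(\cdot,Z))$.

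Let $D$ be a closed, densely defined operator with $D^2=0$ on a space of $L^2$ sections. We represent linear functionals by sections of the dual bundle, so that the pairing $\langle u,\varphi\rangle$ is not affected by a change of norm. The transpose of an operator $A$ is denoted by $A^\vee$.

\begin{definition}
A test pair consists of sequences $u_j\in\cD(D)$ and $\varphi_j\in\cD(D^\vee)$, bounded in the graph norms and supported in a fixed compact set, with $u_j\to0$ weakly. We say that $D$ has the div-curl property if $\langle u_j,\varphi_j\rangle\to0$ for every test pair.
\end{definition}

Here compact sets are allowed to meet the singular locus. To verify the property we may pass to subsequences and take the $u_j$ in a core. Choosing for $\varphi_j$ the scalar product with $u_j$, we see that it forces a bounded, weakly null sequence in $\cD(D)\cap\cD(D^*)$ with supports in a fixed compact set to converge strongly.

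We shall use the following standard facts.
\begin{itemize}
\item[(F1)] If $Z=\{P=0\}\subset\C^n$ then $\dist(\cdot,Z)^{-1}\approx\max_{\alpha\neq0}|\partial^\alpha P/P|^{1/|\alpha|}$, see \cite[Lemma 11.1.4]{Hor}. For $0<p<2$ the mean of $\dist(\cdot,Z)^{-p}$ over a ball of radius $r$ is $\lesssim r^{-p}$, by the volume bound for tubes in \cite{Won}. The constants depend only on $n$, $p$ and $\deg P$.
\item[(F2)] If $f$ is holomorphic and zero-free on a disc of radius $r$, and takes each value at most $d$ times, then $|f'/f|\lesssim d/r$ at the centre. This is Bloch's theorem applied to $\log f$. Hence a given algebraic function, if holomorphic and zero-free on a ball, varies by a bounded factor on the concentric ball of half the radius.
\item[(F3)] Suppose that an open manifold has an exhausting sequence of cut-off functions whose commutators with $D$ are $\lesssim1/g$. If $u$, $Du$ and $u/g$ are in $L^2$, then $u$ is a graph limit of compactly supported smooth sections. This follows by cutting off and mollifying.
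\end{itemize}

\begin{lemma}\label{density}
Let $N$ be a complex manifold of dimension $m$ and let $0\le W\in L^1_{\mathrm{loc}}(N)$. Give $\Omega^{0,\bullet}_c(N)$ the graph seminorm of $\db$ in $L^2(W)$, and let $\psi\in\Omega_c^{0,\bullet}(N)$.
\begin{itemize}
\item[(a)] If the pull-back of $\psi$ to a closed smooth hypersurface vanishes, then $\psi$ is a limit of forms supported off the hypersurface.
\item[(b)] If $W\in L^3_{\mathrm{loc}}$, then $\psi$ is a limit of forms supported off any given analytic set of codimension at least $2$.
\item[(c)] Let $W\in L^3_{\mathrm{loc}}$, let $f:N\to\C^m$ be holomorphic with discrete fibres and let $Y'\subset\C^m$ be analytic of codimension at least $2$. Then $\psi$ is a limit of finite sums of forms $1_Of^*\psi'$, where $O'\subset\C^m\setminus Y'$ is open, $\psi'\in\Omega_c^{0,\bullet}(O')$ and $O$ is a relatively compact component of $f^{-1}(O')$.
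\end{itemize}
\end{lemma}

\begin{proof}
All the statements are local. In (a) let $t$ be an equation of the hypersurface. Write $\psi=\psi_1+\db\psi_2$, where all coefficients of $\psi_1$ and $\psi_2$ vanish for $t=0$, and multiply $\psi_1,\psi_2$ by a cut-off at $|t|\approx\eta$. In (b) a cut-off at distance $\eta$ costs $\eta^{-2}\|W\|_{L^3}(\eta^4)^{2/3}\to0$.

In (c) we may assume by (b) that $\psi$ is supported near a point not over $Y'$ at which $f$ has the form $(s_1^e,s_2,\dots,s_m)$. Subtracting a form $1_Of^*\psi'$ we make the pull-back to $\{s_1=0\}$ vanish. By (a) we are left with forms supported where $f$ is a local isomorphism, and these are sums of the required kind.
\end{proof}

\section{Tame functions and tame norms}\label{sec:tame}

Put $\lambda(t)=\log(1+|t|)$. A \emph{term} is a function on $\R^m$ obtained from affine functions by linear combinations and compositions with $\lambda$.

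\begin{definition}
A function $\Psi$ on $\R^m$ is tame if there are finitely many terms $T_i$ and a constant $C$ such that $\min_i|\Psi-T_i|\le C$ and $|\Psi(y)-\Psi(y')|\le C(1+|y-y'|)$.
\end{definition}

Tame functions are closed under linear combinations, maxima and composition. After a bounded modification they are Lipschitz. We say that a function $\psi$ of one variable \emph{has slope $c$} on an interval if there
$$\psi(t)-\psi(t')=c(t-t')+O(1+\lambda(t-t')).$$

\begin{lemma}\label{onevar}
Let $\Psi(t,y)$ be tame on $\R\times\R^m$. The following hold, with constants independent of $y$.
\begin{itemize}
\item[(a)] There is a finite set $\Theta$ of terms in $y$ such that, on each interval disjoint from $\Theta(y)$, the function $\Psi(\cdot,y)$ has a slope, taken from a fixed finite set.
\item[(b)] The line is a union of boundedly many intervals on which $\Psi(\cdot,y)$ is monotone up to a bounded error.
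\item[(c)] The function $\sup_t\Psi$ is tame or identically $+\infty$. On $\{b\ge a+1\}$ the function $\log\int_a^be^\Psi dt$ is the restriction of a tame function of $(a,b,y)$.
\end{itemize}
\end{lemma}

\begin{proof}
The \emph{depth} of a term is the largest number of nested $\lambda$'s around an occurrence of $t$, and it is $-1$ if $t$ does not occur. Each term $T$ has a slope $c$ on $\R$, namely the coefficient of $t$ outside all the $\lambda$'s. If $c\ne0$ then $T(\cdot,y)$ has a zero $t^*$, and
\begin{equation}\label{zero}
1+|T|\approx1+|t-t^*|.
\end{equation}

We claim that, if $T$ has depth $p\ge0$, there are a finite nonempty set $\Theta$ of terms in $y$ and finitely many terms $g(s,y)$ of depth less than $p$ in $s$ such that, at each point and for one of the $g$,
\begin{equation}\label{prep}
T=ct+g(\lambda(t-\theta),y)+O(1),\qquad\theta\ \text{the point of }\Theta(y)\text{ nearest to }t.
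\end{equation}
This property persists when $\Theta$ is enlarged, because $\lambda(t-\theta)=\max(\lambda(t-\theta'),\lambda(\theta-\theta'))+O(1)$ if $\theta'$ is nearer to $t$ than $\theta$. So it is preserved by linear combinations, and it passes from $T$ to $\lambda(T)$ if $c=0$. If $c\ne0$, apply \eqref{prep} at $t^*$ and put $t_0=-\theta-g(0,y)/c$. Then $t^*-\theta-t_0=O(1+\lambda(t^*-\theta))$, so $\lambda(t^*-\theta)=\lambda(t_0)+O(1)$ and
$$t^*=-g(\lambda(t_0),y)/c+O(1).$$
Thus $t^*$ is within bounded distance of one of finitely many terms, which we add to $\Theta$. By \eqref{zero} we have $\lambda(T)=\lambda(t-t^*)+O(1)$, and the claim follows by induction.

Fix $y$, and let $\psi$ be any continuous function on an interval with $\min_i|\psi-T_i(\cdot,y)|\le C$. The image of a subinterval under $\psi$ is connected, so
\begin{equation}\label{osc}
\operatorname{osc}\psi\le\textstyle\sum_i\operatorname{osc}T_i+O(1)\quad\text{on every subinterval.}
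\end{equation}
Choose $\Theta$ for which \eqref{prep} holds for all the $T_i$, and which contains, up to $O(1)$, the zeros of the differences $T_i-T_j$ of nonzero slope. On an interval disjoint from $\Theta(y)$, and outside a bounded neighbourhood of its ends, \eqref{zero} shows that all the $T_i$ which come within $C$ of $\psi$ have the same slope $c$. Applying \eqref{osc} to $\psi-ct$ gives (a).

We now show, by induction on the depth, that every such $\psi$ satisfies (b), and that $\sup\psi$ (if finite) and $\log\int_a^be^\psi$ are within bounded distance of one of finitely many terms in $y$ and the finite endpoints. For depth $-1$ this follows from \eqref{osc}. Otherwise add the endpoints to $\Theta$, and cut at the points of $\Theta(y)$ and at the midpoints between consecutive ones. Pieces of length at most $2$ are accounted for by the values of $\psi$ on $\Theta(y)$. On a longer piece of nonzero slope, $\psi$ is monotone up to $O(1)$, and both quantities are given by an end value. On a piece of slope zero use the variable $s=\lambda(t-\theta)$, for which $|dt|=e^sds$. By \eqref{prep} the depth has dropped. Finally, the Lipschitz condition in (c) is inherited from $\Psi$.
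\end{proof}

The same statements hold for sums and suprema over integers. A supremum over an interval with variable ends reduces to one over $\R$, by composing with $t\mapsto\max(a,\min(t,b))$.

Let now $\K$ be the function field of an irreducible variety, which we freely replace by a Zariski open subset. A function of a point $x$ and of some real parameters $\tau$ is \emph{tame} if it equals
$$\Psi(\log|f_1(x)|,\dots,\log|f_m(x)|,\tau)+O(1)$$
with $\Psi$ tame and $f_i\in\K^*$. A finite dimensional $\K$-vector space $V$ defines a vector bundle over a Zariski open set. A family of seminorms on its fibres is \emph{tame} if
\begin{equation}\label{tamenorm}
|v|\approx\max_j|\theta_j(v)|e^{\psi_j}
\end{equation}
with finitely many $\theta_j\in V^*$ and tame $\psi_j$. The covectors $\theta_j$ do not depend on the parameters. Norms matter only up to constants, and may be taken Hermitian.

The \emph{defect} of a basis is $\sum\log|e_i|-\log|e_1\wedge\dots\wedge e_r|$. The basis is \emph{quasi-orthogonal} where its defect is below a fixed constant, that is, where $|\sum c_ie_i|\approx\max|c_i||e_i|$. A basis of a complex $(V,\phi)$ is \emph{adapted} if it is homogeneous and consists of pairs $e,\phi e$ and of cycles. The summands of a complex are always taken orthogonal.

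\begin{lemma}\label{linalg}
For a tame norm, the functions $\log|v|$, $0\neq v\in V$, and the defects of bases are tame. The induced norms on subspaces, duals and quotients are tame. There are finitely many bases of $V$ such that, at each point and for all values of the parameters, one of them is quasi-orthogonal. If $V$ is a complex these bases can be chosen adapted.
\end{lemma}

\begin{proof}
For a set $J$ of indices let $\theta_J=\bigwedge_{j\in J}\theta_j$ and $\psi_J=\sum_{j\in J}\psi_j$. If $J$ maximizes $|\theta_J|e^{\psi_J}$ among the sets with $r=\dim V$ elements, Cramer's rule shows that the basis dual to $(\theta_j)_{j\in J}$ is quasi-orthogonal. It also shows that the dual norm of $\theta$ is comparable to
$$\max_{|I|=r-1}|\theta\wedge\theta_I|e^{\psi_I}\Big/\max_{|J|=r}|\theta_J|e^{\psi_J}.$$
This gives all the assertions but the last.

For the last one, start from a quasi-orthogonal homogeneous basis, and pick the matrix entry $\phi_{ji}$ for which $|\phi_{ji}||e_j|/|e_i|$ is largest. If $\eta=\phi_{ji}^{-1}e_i\otimes e_j^*$, then $[\phi,\eta]$ is a bounded projection onto the subcomplex spanned by $e_i$ and $\phi e_i$. Project the basis vectors other than $e_i,e_j$ to its kernel, and repeat. There are finitely many possible sequences of choices, and each produces a basis defined over $\K$.
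\end{proof}

In particular, on a set where the finitely many rational functions involved vary by bounded factors, a single basis is quasi-orthogonal throughout and the lengths of its vectors vary by bounded factors.

\begin{lemma}\label{descent}
Let $\K'/\K$ be a finite Galois extension. A function or a norm, without parameters, whose pull-back is tame over $\K'$ is tame over $\K$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the Galois group. Consider first a function $\psi=\Psi(y)+O(1)$ with $y=(\log|f_1|,\dots,\log|f_m|)$. Choose more than $m|\Gamma|$ vectors $\nu\in\mathbb{Z}^m$, including the standard basis, any $m$ of which are independent. Arrange the numbers $\nu\cdot y(gx)$, $g\in\Gamma$, in decreasing order. They are the logarithms of the moduli of the roots of a polynomial over $\K$, so by its Newton polygon they are tame functions $y_{\nu,i}$ over $\K$.

The function $\operatorname{err}(p)=\max_\nu\min_i|\nu\cdot p-y_{\nu,i}|$ vanishes on the set $\{y(gx)\}$, and by the pigeonhole principle it dominates a multiple of the distance from this set. Hence $\psi=\max_p(\Psi(p)-C\operatorname{err}(p))+O(1)$ for large $C$, where $p$ runs over the points whose coordinates are among the $y_{\nu,i}$. So $\psi$ is tame over $\K$.

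Consider now a norm on $V$. By the first part, the logarithm of the dual norm of each nonzero $\theta\in V^*$ is tame over $\K$. It is therefore enough to find finitely many bases of $V$, one of which is quasi-orthogonal at each point of a Zariski open set. If there were none, there would be an ultrafilter on the covering variety, containing all the nonempty Zariski open sets, along which the defect of every basis of $V$ tends to infinity. From now on, limits and comparisons are taken along this ultrafilter. Some basis $b_1,\dots,b_r$ of $V\otimes\K'$ is quasi-orthogonal.

Let $I\subset\Gamma$ be the subgroup of those $g$ with $|f\circ g|\approx|f|$ for all $f\in\K'$. It preserves finite limits of elements of $\K'$, so for $f\neq0$ the map $g\mapsto\lim(f\circ g)/f$ is a character of $I$. These characters form a group. They separate the points of $I$, since each $g\ne1$ has an eigenfunction with eigenvalue different from $1$. Thus $I$ is abelian, and each character $\chi$ comes from some $f_\chi$.

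Next we find $\varpi\in\K'$ with $|\varpi|\approx1$ and
\begin{equation}\label{peak}
|(\varpi f_\chi b_j)\circ g|=o(|f_\chi b_j|)\quad\text{for all }g\notin I,\ \chi,\ j.
\end{equation}
Given $g\notin I$, the Lipschitz property of tame functions provides $f\in\K'$ such that $\tau=|\log|f\circ g|-\log|f||\to\infty$ and $|(f_\chi b_j)\circ g|\le e^{C\tau}|f_\chi b_j|$ for all $\chi,j$. Two monomials in the minimal polynomial of $f$ have comparable size, so $u=f^a/c$ satisfies $|u|\approx1$ for some $a\ge1$ and $c\in\K$. Let $\zeta\in\C^*$ differ from the limits of all the conjugates of $u$. Then $u/(u-\zeta)^2$ has modulus $\approx1$, all its conjugates are bounded, and its conjugate by $g$ is $O(e^{-\tau})$. A high power of the product of these functions over $g\notin I$ satisfies \eqref{peak}.

Put $e_{\chi j}=\sum_{g\in\Gamma}(\varpi f_\chi b_j)\circ g\in V$. Then
$$\frac{e_{\chi j}}{\varpi f_\chi}=\sum_{g\in I}\chi(g)\,b_j\circ g+o(|b_j|).$$
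These vectors are $O(|b_j|)$, and their sum over $\chi$ is $|I|b_j+o(|b_j|)$. Expanding the determinant we find characters $\chi_j$ for which $(e_{\chi_jj})_j$ is a basis of bounded defect. This is a contradiction.
\end{proof}

\section{Tame complexes}\label{sec:complexes}

\begin{definition}
A tame complex on $\C^n$ consists of a finite dimensional complex $(V,\phi)$ over $\C(x_1,\dots,x_n)$ with a tame norm \eqref{tamenorm}, a finitely generated, graded, $\phi$-stable $\C[x]$-submodule $\cV$ spanning $V$, and a hypersurface $Z$ with singular locus $Y$, such that:
\begin{itemize}
\item[(T1)] off $Z$ the module $\cV$ is free on an adapted basis, called the reference basis; the functions $f_i$ in the weights, and the nonzero minors of the matrix of the $\theta_j$ in this basis, have neither zeros nor poles off $Z$;
\item[(T2)] $|\phi|\lesssim1/d_Z$;
\item[(T3)] $|e|/d_Y\in L^2_{\mathrm{loc}}(\C^n)$ for all $e\in\cV$.
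\end{itemize}
Its operator is the closure of $D=\db+\phi$ on the core $\Omega_c^{0,\bullet}(\C^n)\cdot\cV$, for the flat metric. Its domain is denoted by $\cD$.
\end{definition}

The module $\cV$ prescribes a boundary condition along $Z$. Condition (T1) can always be arranged by enlarging $Z$, which we take nonempty if $n\ge1$.

\medskip\noindent\textbf{Remark.} Assume (T1), and assume only that the elements $e\in\cV$ are square integrable near the generic points of $Z$. Let $t$ be an irreducible equation of a component of $Z$, and $t'$ an equation of the other components. The Lipschitz property of the weights gives, on bounded sets,
\begin{equation}\label{transversal}
|e|^2\lesssim g(|t|)\,|t'|^{-C},\qquad\int_{|t|<1}g(|t|)\,dA(t)<\infty,
\end{equation}
where $g$ has at most polynomial growth. By the \L ojasiewicz inequality, $|t'|$ and $|t|+|dt|$ are bounded below by a power of $d_Y$ at the points whose nearest component is $\{t=0\}$. By the coarea formula, the integral of $|e|^2$ over a bounded part of $\{d_Y>\eta\}$ is then $O(\eta^{-C})$. So (T3) holds once $\cV$ is multiplied by a high power of the ideal of $Y$.

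\begin{theorem}\label{tamethm}
The operator of every tame complex has the div-curl property.
\end{theorem}

The proof occupies the next three sections. We first show that it implies the main result.

\begin{proof}[Proof of Th. \ref{main}]
Pass to a resolution on which the Gauss map of $X$ is regular. Then $\Lambda^{p,0}\otimes E$ extends to it as a Hermitian holomorphic bundle. By this remark and the Hodge star, it suffices to treat $\et_{E,0,\mathrm{rel}}$ for all $E$. By a partition of unity it suffices to prove the div-curl property for $\db_{\min}$ on an affine chart $X_0\subset\C^N$, with the metric induced by the Euclidean one. Take a test pair with $u_j\in\Omega_c^{0,\bullet}(\reg(X_0),E)$.

For a linear map $\ell:\C^N\to\C^n$ of norm at most $1$, put $J=|d\ell_1\wedge\dots\wedge d\ell_n|_h\le1$. By unitary invariance $\int J(x)^{-3/2}d\ell$ is a finite constant, independent of $x$. By the theorems of Fubini and Fatou we can choose $\ell$, and a subsequence, such that $\ell|_{X_0}$ is finite, $J^{-3/2}$ is integrable on bounded sets, and $u_j,\db u_j,\varphi_j,\db^\vee\varphi_j$ are bounded in $L^2(J^{-3/2}\dvol_h)$.

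Let $|\cdot|_\ell$ be the pointwise norm on $E$-valued $(0,\bullet)$-forms given by the pull-back of the flat metric, and put $\|u\|_\ell^2=\int|u|_\ell^2J^{3/2}\dvol_h$. As $|u|\le|u|_\ell\le J^{-1}|u|$, we have
$$\int|u|^2J^{3/2}\dvol_h\le\|u\|_\ell^2\le\int|u|^2J^{-1/2}\dvol_h.$$
So our sequences form a test pair for the closure of $\db$ on $\Omega_c^{0,\bullet}(\reg(X_0),E)$ in the norm $\|\cdot\|_\ell$. We check that this closure is the operator of a tame complex, with $\phi=0$.

Let $V$ be the space of rational sections of $E$, viewed over $\C(\ell_1,\dots,\ell_n)$. Then $\|\cdot\|_\ell$ is the flat $L^2$ norm associated with
$$|v|_x^2=\sum_{\ell(x')=x}|v(x')|^2J(x')^{-1/2}.$$
The norm of any Hermitian holomorphic bundle on $M$ is tame, because the dual bundle becomes globally generated after a very ample twist. In particular $\log J$ is tame. So the norm of $V$ is tame on a Galois closure, and hence tame by Lemma \ref{descent}.

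Let $\cV$ be the module of algebraic sections of $\pi_*E$ over $X_0$, multiplied by the ideal of $\sing(X_0)$ and, as in the Remark, by a power of the ideal of $Y$. Its elements are locally $O(\dist(\cdot,\sing(X_0)))$. Cutting off, we see that its core lies in the closure of $\Omega_c^{0,\bullet}(\reg(X_0),E)$. The opposite inclusion follows from Lemma \ref{density}(c) with $W=J^{-1/2}$ and $Y'=Y$. Indeed, a holomorphic section of $E$ on $O$, extended by zero to $\ell^{-1}(O')$, is locally a holomorphic combination of elements of $\cV$. Now Th. \ref{tamethm} gives $\langle u_j,\varphi_j\rangle\to0$.
\end{proof}

\section{From forms to chains}\label{sec:chains}

Fix a tame complex on $\C^n$, $n\ge1$, and a reduced equation $P$ of $Z$, of degree $d$. Fix linear coordinates $(z,w)\in\C\times\C^{n-1}$ in which $P$ is monic of degree $d$ in $z$. Let $a_1(w),\dots,a_d(w)$ be its roots, and put
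$$\delta(z,w)=\min_i|z-a_i(w)|,\qquad L(w)=\max_{i,j}(1,|\partial a_i/\partial w_j|).$$
Let $\Delta\subset\C^{n-1}$ be a hypersurface containing the discriminant and the zeros of those $\partial a_i/\partial w_j$ that do not vanish identically. It will be enlarged in Section \ref{sec:finite}. Put $U=\C^{n-1}\setminus\Delta$. For $0<\eps\le1$ define
\begin{equation}\label{scales}
\rho=\min(\eps,\dist(w,\Delta)),\qquad\gamma=\min\Big(\frac{\delta}{L},\ \rho\Big(\frac{\rho L}{\delta}\Big)^{1/6}\Big),\qquad\Lambda=\frac{\delta}{\gamma}.
\end{equation}
Then $\gamma\le\rho$ and $1\le\Lambda\le L+(\delta/\rho)^{7/6}$. By (F2) the roots are $CL(w)$-Lipschitz on $B(w,\rho/2)$. Hence $\gamma\lesssim d_Z$, and so $|\phi|\lesssim1/\gamma$. \emph{The bounds for all the operators in this section and the next are independent of $\eps$.}

We shorten the lines by the factor $\Lambda$. For $u=u'+d\bar z\wedge u''$, where $u'$ and $u''$ do not contain $d\bar z$, put
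$$|u|_\Lambda^2=\Lambda^{-3/2}|u'|^2+\Lambda^{1/2}|u''|^2.$$
We assume that
\begin{equation}\label{integrable}
\Lambda^{3/2}|e|^2d_Y^{-2}\in L^1_{\mathrm{loc}}(\C^n)\quad\text{for all }e\in\cV,
\end{equation}
which will be arranged in Section \ref{sec:proof}. Let $\cD_\Lambda$ be the closure of the core for the new norm.

Let $G$ be the space of combinations of the reference basis with coefficients in the span of $z^jP^{-\nu}$, $0\le j\le2\nu d$. Here $\nu$ is a large integer, fixed below. We regard $G$ as a trivial bundle over $\C^{n-1}$, on which $\phi$ acts by a constant matrix.

The formula $\tilde\delta^{-2d!}=\sum_{j\ge1}|\partial_z^jP/P|^{2d!/j}$ defines a smooth function $\tilde\delta\approx\delta$ on $\C^n\setminus Z$. Fix a smooth function $\beta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $k\in\mathbb{Z}$ put $\beta_k=\beta(\log\tilde\delta-k)$ and $\chi_k=\beta_k-\beta_{k-1}$. For a suitable $C_0$, both $\chi_k$ and $\db\beta_k$ are supported in $R_k=\{|\log\delta-k|<C_0\}$. Let $\gamma_k$ be the value of $\gamma$ for $\delta=e^k$, and for $g\in G$ and $w\in U$ put
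$$\|g\|_k^2=\int_{R_k}|g(z,w)|^2\Lambda^{-3/2}dA(z).$$

\begin{lemma}\label{level}
The norms $\|\cdot\|_k$ are tame over the splitting field of $P$, with parameters $k$ and $\log\rho$.
\end{lemma}

\begin{proof}
For large $C$ the sets $R_k\cap\{|z-a_i|<Ce^k\}$ cover $R_k$ and have area $\approx e^{2k}$. On the $i$-th set $\log|z-a_l|=\max(k,\log|a_i-a_l|)+O(1)$, where the maximum is $k$ if $l=i$. So there the weights $\psi_j$, $\log|P|$ and $\log\Lambda$ are tame functions of $(w,k,\log\rho)$, up to $O(1)$. After multiplication by a power of $P$, each $\theta_j(g)$ is a polynomial $p$ in $z$ of bounded degree. Its $L^2$ norm on the $i$-th set is $\approx\max_m|\partial_z^mp(a_i)|e^{(m+1)k}$.
\end{proof}

A \emph{chain} is a pair $x=(x^0,x^1)$ of sequences in $G$ indexed by $\mathbb{Z}$, the degree of $x^1$ being raised by one. We put $(\nabla x^0)_k=x^0_{k+1}-x_k^0$ and
$$\sd x=(\phi x^0,\ \nabla x^0-\phi x^1),\qquad\|x\|^2=\sum_k\|x_k^0\|_k^2+\gamma_k^{-2}\|x^1_k\|_k^2.$$
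Chains of finite norm form a Hilbert space $H_w$. On $(0,\bullet)$-forms on $U$ with values in chains we put $D=\db+\sd$. The map
$$\iota x=\sum_k\chi_kx_k^0-\db\beta_k\wedge x_k^1$$
is bounded for $|\cdot|_\Lambda$ and commutes with $D$.

Fix finitely many homogeneous generators $e$ of $\cV$, including $\phi e$ together with $e$. The \emph{elementary chains} are the finitely supported chains that do not depend on $w$, and the \emph{tails}: $x^1=0$, $x^0_k=z^je$ for $k\le0$ and $x_k^0=0$ for $k>0$, where $0\le j<d$. Let $Y'\subset\C^{n-1}$ be any algebraic set of codimension at least $2$. Let $\cD_H$ be the graph closure of the span of the forms $\psi c$, with $c$ elementary and $\psi\in\Omega^{0,\bullet}_c(\C^{n-1}\setminus Y')$. These forms have finite graph norm by \eqref{integrable}, and $\iota$ maps them into the core. So $\iota\cD_H\subset\cD_\Lambda$.

\begin{proposition}\label{first}
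For large $\nu$ there are $L^2$-bounded operators $\Pi:\cD_\Lambda\to\cD_H$ and $K:\cD_\Lambda\to\cD_\Lambda$, acting along the fibres over $U$, such that
$$[D,\Pi]=0,\qquad1-\iota\Pi=[D,K],\qquad\|K\|\lesssim\eps.$$
The integer $\nu$ does not depend on $\Delta$ or $\eps$, and the operators do not depend on $Y'$.
\end{proposition}

\begin{proof}
\emph{Weight factors.} For two points $z,\zeta$ of the same line put
$$q=\frac{(|z-\zeta|+\delta(z)+\delta(\zeta))^2}{\delta(z)\delta(\zeta)}.$$
Then $q^{-1}\le|z-a_i|/|\zeta-a_i|\le q$. So $\delta$, $\gamma$ and $\Lambda$ change by a factor $\lesssim q^C$ between $\zeta$ and $z$. By (T1) the same holds for the lengths of the reference basis and of the bases dual to subsets of the $\theta_j$.

The metric $|dz|^2/\delta^2+|dw|^2/\gamma^2$ on $(\C\times U)\setminus Z$ is slowly varying in the sense of \cite[\S1.4]{Hor}. Take an associated partition of unity $\eta_\alpha$, supported in small balls of this metric with bounded overlap. Multiplication by $\db\eta_\alpha$ has norm $\lesssim1/\gamma$ for $|\cdot|_\Lambda$. For each $\alpha$ choose one of the above dual bases that is quasi-orthogonal on the ball, and let $\Phi_\alpha$ be its matrix. Number the roots by increasing distance from the centre $\zeta_\alpha$ of the ball, and put
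$$g_{k\alpha}(z)=\begin{cases}\prod_i(z-a_i)^{2^{i-1}}&\text{if }e^k\le\delta(\zeta_\alpha),\\(z-a_1)^{-1}&\text{otherwise,}\end{cases}\qquad\Gamma_{k\alpha}(z,\zeta)=\Phi_\alpha(z)\Phi_\alpha(\zeta)^{-1}\Big(\frac{g_{k\alpha}(z)}{g_{k\alpha}(\zeta)}\Big)^\mu.$$

Let $\zeta$ lie in the ball and let $\delta(z)\approx e^k$. We claim that $|g_{k\alpha}(z)/g_{k\alpha}(\zeta)|\lesssim q^{-1/2}$. In the first case let $r_i=|\zeta-a_i|$, and let $a_j$ be the root nearest to $z$. The ratio $|z-a_i|/r_i$ is $\lesssim1$ for $i>j$, it is $\lesssim r_j/\delta(z)$ for $i<j$, and it equals $\delta(z)/r_j$ for $i=j$. The product is therefore $\lesssim\delta(z)/r_j\lesssim q^{-1/2}$. In the second case $q\lesssim|z-a_1|^2/\delta(\zeta)^2$, which gives the claim. So for any prescribed $A$ we can fix $\mu$ such that
\begin{equation}\label{decay}
|\Gamma_{k\alpha}(z,\zeta)|\lesssim q^{-A}
\end{equation}
as a map from the fibre at $\zeta$ to the fibre at $z$. We take $A$ large compared with all the exponents $C$ above.

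We shall also use $\Gamma_k'=(P(z)/P(\zeta))^{\pm\mu'}$, with the plus sign for $k\le0$ and the minus sign for $k>0$. If $(\zeta,w)$ stays in a compact subset of $\C^n\setminus Z$ then $q\approx e^{|k|}$. So for large $\mu'$ it satisfies \eqref{decay} there, with a constant depending on the compact set. Finally choose $\nu$ so large that $G$ contains the sections $z^je$ and, as functions of $z$, the columns of $(\Gamma_{k\alpha}-1)/(z-\zeta)$ and of $(\Gamma'_k-1)/(z-\zeta)$.

\smallskip
\emph{The operators.} For a smooth $u$ with compact support in $(\C\times U)\setminus Z$ put
$$Tu=\frac1\pi\int\frac{u''(\zeta)}{z-\zeta}dA(\zeta),\qquad(\kappa u)^0_k=\frac1\pi\sum_\alpha\int\frac{\Gamma_{k\alpha}(z,\zeta)-1}{z-\zeta}\eta_\alpha u''(\zeta)\,dA(\zeta),\qquad(\kappa u)^1=0.$$
The Cauchy transform is taken in the reference basis, in which $\phi$ is constant, so $[D,T]=1$. Define $K=T+\iota\kappa$ and $\Pi=-[D,\kappa]$. The required identities hold on such forms $u$.

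The kernel of $K$ is $\pi^{-1}\sum\chi_k(z)\eta_\alpha(\zeta)\Gamma_{k\alpha}/(z-\zeta)$. After integration by parts, and using $\sum\db\eta_\alpha=0$, the $k$-th entries of $\Pi$ are sums of fibre integrals with the kernels
$$\frac{\Gamma_{k+1,\alpha}-\Gamma_{k\alpha}}{z-\zeta}\,\eta_\alpha,\qquad\frac{\Gamma_{k\alpha}-\Gamma_{k\alpha'}}{z-\zeta}\,\eta_{\alpha'}\db\eta_\alpha,\qquad\frac{\phi\Gamma_{k\alpha}-\Gamma_{k\alpha}\phi}{z-\zeta}\,\eta_\alpha.$$
The first gives $(\Pi u)^1$ and the other two give $(\Pi u)^0$. We apply Schur's test for the measure $dA/\delta^2$. Each $R_k$ has bounded measure, and $q\ge\max(\delta(z)/\delta(\zeta),\delta(\zeta)/\delta(z))$. So a kernel of size $q^{-A}/|z-\zeta|$ gains a factor $\delta$, also in the presence of fixed powers of $\gamma$ and $\Lambda$. Since fibre integration removes $d\bar\zeta$, for $|\cdot|_\Lambda$ the gain is $\delta/\Lambda=\gamma$. This compensates for the factor $1/\gamma$ in the norms of $x^1$, $\db\eta_\alpha$ and $\phi$. Thus $\Pi$ and $\gamma^{-1}K$ are bounded.

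We also have $1-\Pi\iota=[D,K_H]$ with $\gamma^{-1}K_H$ bounded. To see this, let $x$ have the single entry $x^1_j=g$, and split $g=g^++g^-$ into its polynomial part and its principal part in $z$. Put $(T_Hx)^0_k=-g^+$ for $k\le j$ and $(T_Hx)_k^0=g^-$ for $k>j$, and let $T_H$ vanish on $x^0$. Then $[D,T_H]=1$ on finitely supported chains, so we may take $K_H=T_H+\kappa\iota$. Now $T\iota x=g^--\beta_jg$. Hence $(K_Hx)^0_k$ coincides with
$$\frac1\pi\sum_\alpha\int\frac{\Gamma_{k\alpha}}{z-\zeta}\,\eta_\alpha(\iota x)''dA(\zeta)$$
on $\{\beta_j=1\}$ if $k\le j$, and on $\{\beta_j=0\}$ if $k>j$. That set contains some $R_{k'}$ with $|k'-k|$ bounded, and $\|\cdot\|_{k'}\approx\|\cdot\|_k$ by Lemma \ref{level}. So \eqref{decay} gives the bound.

All these operators are bounded also for the weaker norms $\|\gamma\,\cdot\|$. For those norms, by (F3), compactly supported smooth elements approximate every form or chain $u$ with $u,Du\in L^2$. So the identities hold for all such $u$. By (F3) again, $Ku$, respectively $K_Hu$, is a graph limit of compactly supported smooth elements in the original norm. In particular $K\cD_\Lambda\subset\cD_\Lambda$ and $\Pi\iota\cD_H\subset\cD_H$.

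\smallskip
\emph{The domains.} It remains to prove that $\Pi\cD_\Lambda\subset\cD_H$. Let $\mathcal{S}$ be the space of smooth forms with compact support disjoint from $Z$ and from $\C\times Y'$. Let $u\in\mathcal{S}$, and define $\kappa'$ like $\kappa$ with $\Gamma_k'$ in place of $\Gamma_{k\alpha}$. Then $[D,\kappa']u$ has a single nonzero entry, which is smooth on all of $\C^{n-1}$. So it lies in $\cD_H$. Moreover $\gamma^{-1}(\kappa-\kappa')$ maps $u$ and $Du$ into $L^2$, so $[D,\kappa-\kappa']u\in\cD_H$ by (F3). Hence $\Pi u\in\cD_H$. We conclude by showing that $\mathcal{S}+\iota\cD_H$ is dense in $\cD_\Lambda$.

The graph norm of a form $\psi e$ of the core is dominated by that of $\psi$ in $L^2(W)$, where $W=\Lambda^{1/2}\sum|e|^2$ and the sum is over the generators. By \eqref{integrable} we may cut off near $Y$. Forms supported off $Z$ lie in the closure of $\mathcal{S}$, by Lemma \ref{density}(b). By Lemma \ref{density}(a), modulo this closure $\psi e$ depends only on $e$ and on the pull-back of $\psi$ to $Z\setminus Y$.

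Take coordinates $(t,s)$ near a point of $Z\setminus Y$, with $Z=\{t=0\}$. We may assume that $\psi$ is a cut-off function of $t$ times a form $\psi_0(s)$. The weight $\int W\,dA(t)$ is locally in $L^3(ds)$, by H\"older's inequality, \eqref{transversal} and \eqref{integrable}. By Lemma \ref{density}(c), applied to $w:Z\to\C^{n-1}$, we may therefore assume that $\psi_0=1_O\psi'(w)$. On the part of $Z$ over $O'$ we have $1_O=\sum_{j<d}c_j(w)z^j$ with holomorphic $c_j$. So we may replace $\psi e$ by $\sum_jc_j\psi'\beta_0z^je$, which is the image under $\iota$ of a combination of tails.
\end{proof}

\section{From chains to a tame complex on the base}\label{sec:finite}

We keep the notation of the previous section.

\begin{proposition}\label{second}
The hypersurface $\Delta$ can be chosen, independently of $\eps$, so that the following holds. For each $\eps$ there are a tame complex on $\C^{n-1}$ with domain $\cD_F$, a set $Y'$, and $L^2$-bounded operators $\mathsf{a}:\cD_H\to\cD_F$, $\mathsf{b}:\cD_F\to\cD_H$ and $K':\cD_H\to\cD_H$, acting along the fibres, such that $\mathsf{a}$ and $\mathsf{b}$ commute with $D$ and
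$$1-\mathsf{b}\mathsf{a}=[D,K'],\qquad\|K'\|\lesssim\eps.$$
\end{proposition}

The proof requires some preparation. Until $\Delta$ is chosen we treat $\log\rho$ as a free parameter, and tameness refers to the splitting field of $P$.

Choose adapted bases of $G$ as in Lemma \ref{linalg}. Put $k_*=\log(\rho L)$, so that $\gamma_k\le\rho e^{-|k-k_*|/6}$. Consider the weights $\omega_k$ given by the squared lengths $\|e\|_k^2$ of the vectors of these bases, and by the coefficients $e^{2\psi_j}$ in the formula \eqref{tamenorm} for $\|\cdot\|_k$. By Lemma \ref{onevar}(a) there is a finite set $\Theta$ of tame functions, containing $k_*$, such that each $\log\omega_k$ has a slope on every interval disjoint from $\Theta$. We call an interval \emph{good} if it lies in a bounded neighbourhood of such an interval.

Let $o$ be an end of an interval $I$, and let the sequence $p$ vanish at $o$. By the Cauchy-Schwarz inequality,
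\begin{equation}\label{hardy}
\sum_I\omega_k|p_k|^2\le\mathcal{H}_o^2\sum_I\omega_k\gamma_k^{-2}|\nabla p_k|^2,\qquad\mathcal{H}_o^2:=\sum_{k\in I}\omega_k\sum_{l\text{ between }o\text{ and }k}\frac{\gamma_l^2}{\omega_l}.
\end{equation}
\emph{If $I$ is good, then $\mathcal{H}_o\lesssim\rho$ for one of its ends}, which may be infinite. Indeed, take the end far from $k_*$ if $\log(\omega/\gamma^2)$ has a positive slope in that direction, and the near end otherwise. Then the $k$-th summand is $\lesssim\gamma_k^2(1+|k-k_*|)^C$.

Apply Lemma \ref{onevar}(b) to the defects of the adapted bases. An interval on which they are all monotone up to a bounded error can be cut in two, so that a single basis is quasi-orthogonal on each part. So there is a fixed integer $s$ such that $\mathbb{Z}$ can always be cut into at most $s$ good intervals, each with a quasi-orthogonal adapted basis.

A \emph{system of nodes} is a sequence of integers $\bk=(k_1<\dots<k_m)$ with gaps at least $s$. We put $k_0=-\infty$ and $k_{m+1}=+\infty$. Let $\mathcal{G}$ be the span over $\C(w)$ of the sections $z^je$. Let $F_m$ be the complex of finite chains $(x^0_0,\dots,x^0_{m+1};x^1_0,\dots,x^1_m)$ with $x_0^0\in\mathcal{G}$ and $x^0_{m+1}=0$. On the span of the elementary chains we have the surjective morphism
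$$r_\bk x=\Big((x^0_{k_i})_i\ ;\ \big(\textstyle\sum_{k_i\le k<k_{i+1}}x^1_k\big)_i\Big)\in F_m.$$
Let $H'_w$ be the completion of this span for the norm $\|x\|_1^2=\|x\|^2+\rho^2\|\sd x\|^2$, and let $N_\bk$ be the quotient seminorm on $F_m$. The next lemma is what keeps the induction inside the tame class.

\begin{lemma}\label{effective}
For each $m$ the seminorm $N_\bk$ is tame, with parameters $\bk$ and $\log\rho$.
\end{lemma}

\begin{proof}
We start with two scalar problems on a finite interval $[a,b]$. Let $c_k,v_k>0$ have tame logarithms, and put $\mathcal{R}_t=\sum_{a\le k<t}c_k^{-1}$ and $\mathcal{M}_t=\sum_{a\le k\le t}v_k$. The minimum of $\sum c_k|y_k|^2$, for given $\sum y_k$, is $|\sum y_k|^2/\mathcal{R}_b$. The minimum of $Q(x)=\sum c_k|\nabla x_k|^2+\sum v_k|x_k|^2$, for given $x_a$ and $x_b$, is comparable to
\begin{equation}\label{network}
A|x_a|^2+B|x_b|^2+|x_a-x_b|^2/\mathcal{R}_b,
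\end{equation}
where $A$ and $B$ are the minima of $Q$ under the single condition $x_a=1$, respectively $x_b=1$. Indeed each summand is a lower bound. Conversely, by the maximum principle, the minimum has the form $A'|x_a|^2+B'|x_b|^2+C'|x_a-x_b|^2$ with nonnegative coefficients. Clearly $A'\le A$ and $B'\le B$. For the minimizer with $x_a=1$ and $x_b=0$ the numbers $c_k(x_k-x_{k+1})$ decrease and the last one is $C'$, whence $C'\le1/\mathcal{R}_b$.

Moreover
\begin{equation}\label{muck}
A\approx\max_{a\le t\le b}\min(\mathcal{M}_t,1/\mathcal{R}_t).
\end{equation}
For the lower bound, either $|x|\ge1/2$ on $[a,t]$ or $x$ drops there by $1/2$. For the upper bound let $t$ be the last index with $\mathcal{M}_t\le1/\mathcal{R}_t$. Take $x=1$ if $t=b$, and $x_k=\max(0,1-\mathcal{R}_k/\mathcal{R}_{t+1})$ otherwise. There is a symmetric formula for $B$. By Lemma \ref{onevar}(c), the coefficients in \eqref{network} have tame logarithms.

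Next fix an adapted basis, and on $[a,b]$ replace $\|\cdot\|_k$ by the diagonal norm that gives the basis vectors the same lengths. The diagonal norm always dominates the true one, up to a constant, and the two are comparable where the basis is quasi-orthogonal. Let $e,e'=\phi e$ be a pair of the basis, with squared lengths $\omega,\omega'$. For $x^0=xe+x'e'$ and $x^1=ye+y'e'$ the contribution to $\|\cdot\|_1^2$ is comparable to the sum over $k$ of
$$(\omega+\rho^2\omega')|x|^2+\frac{\rho^2\omega}{\gamma^2}|\nabla x|^2+\frac{\omega'}{\gamma^2}|y'|^2+\Big[\frac{\omega}{\gamma^2}|y|^2+\omega'|x'|^2+\frac{\rho^2\omega'}{\gamma^2}|g|^2\Big],\qquad g=\nabla x'-y.$$
An unpaired cycle contributes the same expression with $\omega'=0$. Let $p$ be the primitive of $g$ that vanishes at an end $o$, and put $\xi=x'-p$, so that $y=\nabla\xi$. By \eqref{hardy}, replacing $|x'|^2$ by $|\xi|^2$ changes the sum of the brackets by a factor $\lesssim1+\mathcal{H}_o^2/\rho^2$. After this replacement $x,y',\xi,g$ are uncoupled. Prescribing $x'_a,x'_b,\sum y$ amounts to prescribing $\xi_a,\xi_b,\sum g$, through a constant matrix. So we are reduced to the two scalar problems.

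Multiply their solution by $1+\mathcal{H}_o^2/\rho^2$, and sum over the basis. We obtain the square of a tame norm on the data $(x^0_a,x^0_b,\sum x^1_k)$. This norm always dominates the true quotient norm. It is comparable to it when $[a,b]$ is good, the basis is quasi-orthogonal and the ends $o$ are well chosen.

For large $T$ let $N_T$ be the quotient norm computed with the chains for which $x^0$ is constant on $k\le-T$ and zero on $k\ge T$, and $x^1$ vanishes outside $[-T,T)$. Then $N_T$ decreases to $N_\bk$. The constant part contributes a tame norm on $\mathcal{G}$, by Lemma \ref{onevar}(c). Indeed, if $\theta_j$ does not vanish on $\mathcal{G}$ then $\sum_{k<0}e^{2\psi_j}$ converges, because the $z^je$ are locally square integrable on almost every line.

Cut each of the $m+1$ intervals of $[-T,T]$ determined by $\bk$ into $s$ pieces, and choose a basis and ends on each piece. Add the norms constructed above, and pass to the quotient $F_m$. By Lemma \ref{linalg} we get finitely many families of tame norms, which have $T$ and the cut points as extra parameters. Every member dominates $N_T$, and some member is comparable to $N_T$. Let $\theta$ run over the finitely many covectors of these families, and let a star denote the dual norm. Then $N_T\approx\max_\theta|\theta|/N_T^*(\theta)$, and in the limit
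$$N_\bk\approx\max_\theta|\theta|/N^*_\bk(\theta).$$
Up to $O(1)$, $\log N_\bk^*(\theta)$ is the supremum of the logarithm of the dual norm of $\theta$ over all the families and their extra parameters. By Lemma \ref{onevar}(c) it is tame or identically $+\infty$.
\end{proof}

We now fix the nodes. Order the values of the functions in $\Theta$ and of their Galois conjugates, add $(s+1)i$ to the $i$-th, and take integer parts. This gives a tame system $\bk(w)$, all of whose intervals are good. Let $F$ be the quotient of the corresponding $F_m$ by its null vectors, with the norm $N=N_{\bk(w)}$. The null space is Galois invariant, so $F$ is defined over $\C(w)$.

Next we fix $\Delta$. Lemma \ref{effective} is needed only for this $m$ and for $m\le s$, so finitely many algebraic functions and bases are involved, and none of them depends on $\rho$. Enlarge $\Delta$ so that over $U$ all these functions are holomorphic and zero-free, all these bases are frames, and $\mathcal{G}$ and the null spaces are subbundles, the first one being generated by the $z^je$. From now on $\rho$ is given by \eqref{scales}. By (F1) and Lemma \ref{descent}, $N$ and $\bk(w)$ are tame over $\C(w)$.

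A family of Hilbert spaces over $U$ is \emph{slow} if it has holomorphic trivializations over the balls $Q=B(w,\rho(w)/2)$ that are uniformly bounded together with their inverses.

\begin{lemma}\label{slow}
The families $F$, $H$ and $H'$ are slow. Smooth $H'$-valued forms with compact support in $U$ belong to $\cD_H$.
\end{lemma}

\begin{proof}
For $F$ this follows from (F2) and the observation after Lemma \ref{linalg}. Given $Q$, choose a system of $m\le s$ nodes such that each of its intervals $I$ has an adapted basis that is quasi-orthogonal for all $w\in Q$. Expanding the entries of a chain in these bases trivializes $H$.

In the basis attached to $I$ the operator $\sd$ is constant. So the contribution of $I$ to $\|\cdot\|_1^2$ is equivalent to a Hermitian form that does not depend on $w\in Q$. Let $H_I$ be the closure of the finitely supported chains on $I$ with zero end values and $\sum x^1_k=0$. Then $H'_w$ is the direct sum of the constant spaces $H_I$ and of $F_m$ modulo null vectors. The latter is embedded by taking, on each $I$, the extension orthogonal to $H_I$, and it is slow by Lemma \ref{effective}.

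The sections that are constant in the resulting trivialization are uniform limits on $Q$ of holomorphic combinations of elementary chains. With Lemma \ref{density}(b) this gives the last assertion.
\end{proof}

\begin{proof}[Proof of Prop. \ref{second}]
We use partitions of unity $\chi_Q$ subordinate to balls $Q$ of radius $c\rho$, with bounded overlap and $|d\chi_Q|\lesssim1/\rho$. Here $c$ is a small constant. By the Cauchy estimates, a bounded holomorphic family of operators between slow families varies by $O(c)$ on such a ball.

\smallskip
\emph{From $H$ to $H'$.} Let $\rho_Q$ be the value of $\rho$ at the centre of $Q$. The map $x\mapsto(x,\rho_Q\sd x)$ is a holomorphic family of embeddings $H'\to H\oplus H$, uniformly bounded below. By a Neumann series it has a bounded holomorphic left inverse on $Q$. This means that $1=A_Q+E_Q\sd$ on $H'$, where $A_Q,E_Q:H\to H'$ have degrees $0,-1$ and norms $O(1),O(\rho)$. Put $E=\sum\chi_QE_Q$. Then
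$$S:=1-[D,E]=\sum_Q\chi_Q(A_Q-\sd E_Q)-\db\chi_Q\wedge E_Q$$
is bounded from $H$-valued forms to $H'$-valued forms, and it commutes with $D$.

\smallskip
\emph{From $H'$ to $F$.} For two systems with the same number of nodes we have $r_{\bk'}-r_\bk=[\sd,\sigma_{\bk\bk'}]$, where
$$\sigma_{\bk\bk'}x=\Big(\big(\textstyle\sum_{k_i\le k<k'_i}x^1_k\big)_i\ ;\ 0\Big)$$
with oriented sums. Also $\sigma_{\bk\bk'}+\sigma_{\bk'\bk''}=\sigma_{\bk\bk''}$. Suppose that $\bk-\bk'$ is bounded. Lift $\sigma_{\bk\bk'}x$ to the chain supported at the nodes $k_i$, and use that $\phi$ has norm $\lesssim1/\gamma_k$. This gives $N_\bk(\sigma_{\bk\bk'}x)\lesssim\rho\|x\|$.

Let $\bk_Q$ be the value of $\bk(w)$ at the centre of $Q$, and on a ball $Q_0$ put
$$r=r_{\bk_{Q_0}}+\Big[D,\sum_Q\chi_Q\,\sigma_{\bk_{Q_0}\bk_Q}\Big].$$
This does not depend on $Q_0$. It is a bounded map from $H'$-valued forms to $F$-valued forms, and it commutes with $D$.

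The kernel of $r_{\bk_{Q_0}}:H'_w\to F_w$ is the closure of the finitely supported chains for which $x^0$ vanishes at the nodes and $x^1$ has sum zero on each interval. On this kernel $x\mapsto(\nabla^{-1}x^1,0)$ is a contraction. It has norm $O(\rho)$ for $\|\cdot\|$, by \eqref{hardy} applied to each covector of $\|\cdot\|_k$. Being a contraction, it then has norm $O(\rho)$ for $\|\cdot\|_1$ too.

Give the mapping cone of $r$ the norm $\|x\|_1+N(f)/\rho$. Its differential is $\db+\sd^0+\sd^1$, where $\sd^i$ has form degree $i$ and norm $O(1/\rho)$. The derivatives of $\sd^0$ in the slow trivializations are $O(\rho^{-2})$. At each point the complex defined by $\sd^0$ is isomorphic to the cone of $r_{\bk_{Q_0}}$, by a bounded triangular map built from the $\sigma$'s. So it has a contraction of norm $O(\rho)$.

Freeze these contractions on balls of radius $c'\rho$, with $c'$ small, and patch them to an operator $T$. Then $[D,T]$ is the identity, plus an operator of norm at most $1/2$, plus a bounded operator that raises the form degree. It is therefore invertible, and $T[D,T]^{-1}$ contracts the cone with norm $O(\rho)$. The components of this contraction give a bounded morphism $\mathsf{b}$ from $F$-valued forms to $H'$-valued forms, and a homotopy $E'$ of norm $O(\rho)$ with $1-\mathsf{b}r=[D,E']$. We put
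$$\mathsf{a}=rS,\qquad K'=E+E'S.$$
All these operators are smooth over $U$, and $1-\mathsf{b}\mathsf{a}=[D,K']$.

\smallskip
\emph{The domains.} Write $\equiv$ for equality modulo the graph closure of the smooth forms with compact support in $U$ and values in $H'$ or in $F$. Our operators respect $\equiv$. Let $x=\psi c$ with $c$ elementary. Then $x$ and $Dx$ are square integrable for $\|\cdot\|_1$, because $\sd c$ is a polynomial combination of elementary chains. Since all our homotopies have norm $O(\rho)$, (F3) gives
\begin{equation}\label{congr}
Sx\equiv x,\qquad\mathsf{b}rx\equiv x,\qquad K'x\equiv0.
\end{equation}

Let $t$ be an equation of a component of $\Delta$. Near a generic point of this component each $k_i(w)$ is a tame function of $\log|t|$. By Lemma \ref{onevar}(b) it stays bounded or tends to $\pm\infty$ as $t\to0$. Form a limit system $\bk^\infty$, replacing the bounded nodes by fixed integers and the others by $\pm\infty$. The map $r_{\bk^\infty}$ is defined on elementary chains. Close enough to the component, the unbounded nodes have left the finite range in which $c$ and $\sd c$ vary. There $rx$ differs from $\psi\,r_{\bk^\infty}c$ by $[D,\sigma]x$, where $\sigma$ moves only the bounded nodes and so has norm $O(\rho)$. Hence
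\begin{equation}\label{limit}
rx\equiv\psi\,r_{\bk^\infty}c
\end{equation}
for $\psi$ supported near such a point.

At the generic point of the component consider the module generated by the sections $r_{\bk^\infty}c$, and by an adapted basis of $F$ multiplied by a high power of $t$. It is finitely generated and $\sd$-stable. Its elements are square integrable near generic points, by \eqref{limit}, and the generators of the second kind give forms $\equiv0$. Let $\cV_F$ be the module of the algebraic sections of $F$ over $U$ that belong to these modules along all the components of $\Delta$.

Choose a hypersurface $Z'\supset\Delta$ satisfying (T1). Take it so large that $Y'=\sing(Z')$ contains the points of $\Delta$ where \eqref{limit} fails, or where the listed sections are not local generators of $\cV_F$. Multiply $\cV_F$ by a power of the ideal of $Y'$ to obtain (T3). Condition (T2) holds because $\sd$ has norm at most $1/\rho$ on $F$. So we have a tame complex. By (T3) the forms of its core that are supported off $Y'$ are dense in its domain $\cD_F$. Now \eqref{congr}, \eqref{limit} and Lemma \ref{slow} give $\mathsf{a}\cD_H\subset\cD_F$, $\mathsf{b}\cD_F\subset\cD_H$ and $K'\cD_H\subset\cD_H$.
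\end{proof}

\section{The div-curl property}\label{sec:proof}

It remains to compare the original norm with $|\cdot|_\Lambda$. The function $\Lambda$ is unbounded, but its means over the balls $B_x=B(x,d_Z(x)/2)$ can be controlled. For $v\in\C^{n-1}$ with $|v|<1$ we use the coordinates $(z,w)$ defined by $x=(z,w+zv)$. For almost every $v$ they satisfy the requirements of Section \ref{sec:chains}, once $P$ is multiplied by a constant.

\begin{lemma}\label{direction}
There is a measurable function $W_v(x)\ge1$, with $\int W_v(x)\,dv\lesssim1$ uniformly in $x\notin Z$, such that for $x$ in a bounded set
\begin{equation}\label{mean}
\frac1{|B_x|}\int_{B_x}\Lambda^{3/2}\lesssim W_v(x)\,(1+d_Z(x)/\eps)^2.
\end{equation}
The function $W_v$ does not depend on $\Delta$ or $\eps$, and the constant in \eqref{mean} does not depend on $\eps$.
\end{lemma}

\begin{proof}
Let $L_v$ be the function $L$ for the direction $v$, viewed on $\C^n$. Fix $x\notin Z$. The roots of $t\mapsto P(x+t(1,v))$ are $b_i=a_i-z\neq0$, and implicit differentiation gives
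$$\frac{\partial a_i}{\partial w_j}=\frac{\partial\log b_i}{\partial v_j}.$$
On almost every line parallel to the $v_j$-axis the $b_i$ are distinct and holomorphic outside a bounded number of points, and a nonconstant branch takes each value at most $d$ times. By (F2) we get $\int L_v(x)^{7/4}dv\lesssim1$. Put $r=\dist(x,Z)$, and let $W_v(x)$ be the mean of $L_v^{7/4}$ over $B(x,Cr)$, for a large constant $C$.

We claim that $\delta\lesssim rW_v(x)^{4/7}$ on $B_x$. Let $\Sigma$ be a circle in a complex line of $\C^{n-1}$. The roots over $\Sigma$ trace at most $d$ closed curves, of total length $\lesssim\int_\Sigma L$. Cover them by disjoint closed discs of total radius $\lesssim\int_\Sigma L$. The complement of the discs is connected. By the argument principle, for $z$ in this complement $P(z,\cdot)$ has no zeros inside $\Sigma$, since this is so for large $z$. So the roots over the interior of $\Sigma$ stay in the discs, and each disc contains a constant number of them. The Hausdorff distance between the sets of roots over two interior points is therefore $\lesssim\int_\Sigma L$.

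Let $w$ be the coordinate of $x$, let $|w_0-w|\le2r$ and let $|w'-w_0|<5r$. Apply the above to the circles centred at $w_0$, with radii between $6r$ and $7r$, in the line through $w'$. Then average over the radius and over $w'$. We find that the mean over $w'\in B(w,3r)$ of the Hausdorff distance between the roots over $w_0$ and over $w'$ is $\lesssim rW_v(x)^{4/7}$. By the triangle inequality the same bound holds between any two such points $w_0$. One of them lies under a point of $Z$ nearest to $x$, and the claim follows.

Finally $\Lambda^{3/2}\lesssim L^{3/2}+(\delta/\rho)^{7/4}$, and by (F1) the mean of $(r/\rho)^{7/4}$ over $B_x$ is $\lesssim(1+r/\eps)^{7/4}$.
\end{proof}

The next lemma allows us to use such means. Kernels are measured from the fibre at $x'$ to the fibre at $x$.

\begin{lemma}\label{smoothing}
There are operators $S$ and $K_0$ preserving $\cD$, with $1-S=[D,K_0]$, whose kernels are supported in $|x-x'|\le d_Z(x)/10$ and are $O(d_Z^{-2n})$ and $O(|x-x'|^{1-2n})$ respectively. The operator $K_0$ is compact on forms supported in a bounded set.
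\end{lemma}

\begin{proof}
Take a partition of unity $\eta_\alpha$ subordinate to balls of radius $cd_Z$, with $c$ small. By (T1) and (F2), near each ball there is a quasi-orthogonal holomorphic frame whose lengths vary by bounded factors. In this frame let $T_\alpha$ be the convolution with the Bochner-Martinelli kernel, cut off at the radius of the ball. Then $1-[\db,T_\alpha]$ has a kernel $O(d_Z^{-2n})$.

Put $T=\sum T_\alpha\eta_\alpha$. By (T2), the kernel of $S_0=1-[D,T]$ is $O(d_Z^{-1}|x-x'|^{1-2n})$. We take $S=S_0^{2n+1}$ and $K_0=T(1+S_0+\dots+S_0^{2n})$. The operator $d_Z^{-1}K_0$ is bounded, so $K_0$ preserves $\cD$ by (F3). Its part over $\{d_Z<\eta\}$ has norm $O(\eta)$, and the rest has a weakly singular kernel. This gives the compactness.
\end{proof}

\begin{proof}[Proof of Th. \ref{tamethm}]
We use induction on $n$. For $n=0$ the space is finite dimensional. Let $n\ge1$, and take a test pair with $u_j$ in the core. After passing to a subsequence and subtracting the weak limit, we may assume that $\varphi_j\to0$ weakly too.

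By Lemma \ref{direction} and the theorems of Fubini and Fatou, we can choose $v$ and a subsequence such that $W_v|e|^2d_Y^{-2}\in L^1_{\mathrm{loc}}$ for all $e\in\cV$, and such that $u_j,Du_j,\varphi_j,D^\vee\varphi_j$ are bounded in $L^2(W_v)$. Choose $\Delta$ as in Prop. \ref{second}, and fix $\eps$. By \eqref{mean} and the mean value inequality for holomorphic sections, \eqref{integrable} holds. It even holds with $|e|$ replaced by its supremum over $B(x,d_Z(x)/10)$.

Put $\tilde u_j=Su_j$ and $\tilde\varphi_j=S^\vee\varphi_j$, with $S$ as in Lemma \ref{smoothing}. Since $1-S^2=[D,K_0(1+S)]$ and $K_0$ is compact,
$$\langle u_j,\varphi_j\rangle-\langle\tilde u_j,\tilde\varphi_j\rangle\to0.$$
For $u$ in the core, both $Su$ and $K_0u/d_Z$ are bounded by the above suprema of the $|e|$. By (F3), applied in $L^2(\Lambda^{1/2})$, it follows that $\tilde u_j\in\cD_\Lambda$.

Let $f_j$ be one of the four sequences $u_j,Du_j,\varphi_j,D^\vee\varphi_j$, and let $\tilde f_j$ be its image under $S$ or $S^\vee$. The kernel bound and \eqref{mean} give
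$$\int_{d_Z\le\eps}|\tilde f_j|^2\Lambda^{3/2}\lesssim\int|f_j|^2W_v\lesssim1.$$
On $\{d_Z>\eps\}$ the $\tilde f_j$ are uniformly bounded, have bounded supports and tend to $0$ pointwise. By dominated convergence,
\begin{equation}\label{uniform}
\limsup_j\int|\tilde f_j|^2\Lambda^{3/2}\le C,\quad\text{with $C$ independent of }\eps.
\end{equation}
Both $|\cdot|_\Lambda^2$ and its dual are at most $\Lambda^{3/2}|\cdot|^2$. So $(\tilde u_j,\tilde\varphi_j)$ is a test pair for $\cD_\Lambda$.

By Prop. \ref{first} and Prop. \ref{second}, on $\cD_\Lambda$ we have
$$1=(\iota\mathsf{b})(\mathsf{a}\Pi)+[D,K+\iota K'\Pi].$$
The sequences $\mathsf{a}\Pi\tilde u_j$ and $(\iota\mathsf{b})^\vee\tilde\varphi_j$ form a test pair for a tame complex on $\C^{n-1}$. By induction their pairing tends to $0$. The homotopy has norm $\lesssim\eps$, so \eqref{uniform} gives $\limsup|\langle u_j,\varphi_j\rangle|\lesssim\eps$. The subsequence was chosen independently of $\eps$, and letting $\eps\to0$ ends the proof.
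\end{proof}

\section{Analytic K-homology classes for projective varieties}

Let $X$, $M$ and $E$ be as in Th. \ref{main}. We begin with the consequences for cohomology.

\begin{corollary}
For all $p$ and $q$ the following hold.
\begin{itemize}
\item The operators $\db_{\max}$ and $\db_{\min}$ on $E$-valued $(p,q)$-forms have closed range and compact Green operators.
\item The groups $H^{p,q}_{2,\db_{\max/\min}}(\reg(X),E)$ are finite dimensional, and each class has a unique representative in the kernel of $\et_{E,p,\mathrm{abs/rel}}$.
\item Integration gives a perfect pairing between $H^{p,q}_{2,\db_{\max}}(\reg(X),E)$ and $H^{n-p,n-q}_{2,\db_{\min}}(\reg(X),E^*)$.
\end{itemize}
\end{corollary}

\begin{proof}
The first two statements hold for every Hilbert complex whose rolled-up operator has compact resolvent, see \cite{BL}. The third follows because the Hodge star exchanges the two spaces of harmonic forms.
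\end{proof}

In particular the Euler characteristics $\chi^p_{2,\max/\min}(X,E)$ of the two complexes are defined. We can now remove, for projective varieties, the assumptions on the singular locus and on the dimension in \cite[Prop. 3.6--3.8]{BP}.

\begin{theorem}
The operators $\et_{E,p,\mathrm{abs}}$ and $\et_{E,p,\mathrm{rel}}$ define even unbounded Fredholm modules for $C(X)$. Their classes in $K_0(X)$ have the following properties.
\begin{itemize}
\item They do not depend on the Hermitian metrics of $\C\mathbb{P}^N$ and of $E$.
\item For every holomorphic vector bundle $F$ on $X$,
$$\chi^p_{2,\max/\min}(X,E\otimes\pi^*F)=\langle\operatorname{ch}(F),\Ch_*[\et_{E,p,\mathrm{abs/rel}}]\rangle.$$
\item The difference $[\et_{E,p,\mathrm{abs/rel}}]-\pi_*[\et_{M,E,p}]$ lies in the image of $K_0(\sing(X))$. In particular its Chern character vanishes in degrees greater than $2\dim(\sing(X))$.
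\end{itemize}
\end{theorem}

\begin{proof}
The smooth functions on $X$ form a dense $*$-subalgebra $S(X)$ of $C(X)$. They have bounded differentials, so they preserve both domains and have bounded commutators with the operators, see \cite[Prop. 3.1--3.3]{BP}. The resolvents are compact by Th. \ref{main}. With the grading by the parity of $q$ we obtain unbounded Fredholm modules, and hence classes in $K_0(X)$ by \cite{BJ}. All the metrics in question are quasi-isometric, and the independence of the metrics follows from the argument of \cite{Hil}, exactly as in \cite[Prop. 3.6]{BP}.

A holomorphic bundle $F$ on $X$ is the image of a projection $e$ with entries in $S(X)$. The twisted operator differs from $e\,\et\,e$ by a bounded operator. Its index is therefore the pairing of $[F]\in K^0(X)$ with the K-homology class, and this gives the second property.

For the third we use excision, as in \cite{Has} and \cite{Lott}. Both classes restrict in $KK_0(C_0(\reg(X)),\C)$ to the class of the Dolbeault operator of the open manifold $\reg(X)$. That class depends neither on the metrics nor on the self-adjoint extension, see \cite[Ch. 10 and 11]{HR}. We conclude by the exact sequence of the pair $(X,\sing(X))$.
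\end{proof}

\end{document}
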